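\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\wb}{\overline{w}}

\title{Latent Homophily and Nonparametric Contagion \\ in Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Friends may act alike because they influence each other or because unobserved traits made them friends. Separating the two is widely thought to require a parametric model, auxiliary variables, or a network dense enough to reveal the traits. This paper shows that one sparse network with an arbitrary bounded link kernel is enough. For nonlinear, heterogeneous and history-dependent contagion observed from its start, a positivity condition identifies the effects of intervening on what individuals see of their peers after the initial period. Effects of initial behavior are identified for generic kernels, but not for all. The instruments are paths of the network itself. We give estimators that converge at rate $1/\log n$ uniformly over kernels, and at the parametric rate when the kernel has finite rank.
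\end{abstract}

\section{Introduction}
Can observational data tell us how much behavior spreads through a social network? After the debate on contagious obesity \citep{cf07}, the standard answer became that of \citet{st11}: ``any direct contagion effects cannot be nonparametrically identified from observational data.'' The obstacle is latent homophily. Unobserved traits drive both friendship and behavior, so a friend's past behavior predicts one's own even when nobody influences anybody.

Shalizi and Thomas suggested a way out: under suitable assumptions on link formation, the network may carry the missing information. \citet{ms23} confirm this when influence is linear and the network follows a block model or a latent space model in which every individual's traits can be estimated consistently. They point out that such estimates are unavailable for general link kernels. When each person has only a few friends, consistent estimates of the traits do not exist at all. Whether contagion is identified with an unknown kernel, an unknown form of influence and bounded average degree has remained open.

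This paper gives an affirmative answer for discrete behavior observed from its start. Links form independently given latent types, through any bounded kernel on any type space. Each individual responds to the histories of her peers through her own response function, which may be arbitrarily related to her type. We require only that types do not rule out feasible behavior after the initial period.

Our starting point is an idea of \citet{bm26}. They study a mismeasured characteristic in the linear-in-means model, and show that the dependence between characteristics and links that causes the bias also supplies the cure. Moments at network distance zero are contaminated, but the characteristics of more distant individuals are internal instruments that recover them. We apply this idea to a link. The causal question concerns a link across which a person sees something other than what her peer really does. No such link is in the data. The data do contain \emph{paths} that begin with the desired behavior and end at the intended peer, and we extrapolate from these paths to a detour of length zero. No relevance condition is needed. Because links are symmetric, any difference between types that the paths miss is a difference that does not affect links, and hence does not confound.

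We obtain three sets of results. First, the distribution of responses to any sequence of peer behaviors after the initial period is identified, jointly across connected individuals (Theorem~\ref{thm:main}). So is the course of the process under network-wide changes in exposure (Corollary~\ref{cor:policy}). In particular, one can recover how similar friends would have been without contagion. Second, the effects of initial behavior, on which links may depend directly, are identified under a range condition (Theorem~\ref{thm:initial}). This condition holds for generic kernels and cannot be dropped. Third, path counts yield uniformly consistent estimators, and root-$n$ consistent ones in all finite-rank models.

\paragraph{Related literature.}
A first strand controls for latent traits by learning them from links. Besides \citet{ms23}, it includes \citet{jm21}, \citet{auerbach22} and \citet{hl26}. These papers consider linear or partially linear outcomes in networks with growing degrees. \citet{liu26} also notes that latent positions cannot be estimated consistently when degrees are bounded. \citet{jochmans23} avoids estimating traits by using leave-own-out networks as instruments, within the linear-in-means model.

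A second strand allows for general forms of influence. \citet{vg13} derive tests and lower bounds, and \citet{clark26} derives sensitivity bounds. The closest point identification result is that of \citet{et24}, who build on \citet{mgt18}. They assume two negative control variables, the existence of a bridge function, and a completeness condition. We make none of these assumptions in Theorem~\ref{thm:main}. On the other hand, they do not model link formation and they allow for shared contexts. Our path weights play the role of approximate treatment bridge functions \citep{cui24}, nested over time as in \citet{ying23}. Here they are explicit, and their existence is proved. There is no conflict with \citet{st11}, whose argument uses the causal graph alone, whereas we use that one kernel generates every link.

Several of our tools are borrowed. Replacing an edge by a linear combination of paths is the ``connector'' of \citet{ls09}. What we add is a labeling of the path that preserves the link between types while cutting the transmission of behavior. We also use subgraph counts as moments \citep{bcl11}, the branching approximation of sparse graphs \citep{bjr07}, the dynamic cavity factorization \citep{km11}, edge interventions \citep{st16}, and Chebyshev filters for ill-posed equations \citep{ehn96}.

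\paragraph{Outline of the paper.}
Section~\ref{sec:setup} sets out the model and the causal quantities. Section~\ref{sec:bias} computes the limits of observable frequencies and the bias of a naive comparison. Section~\ref{sec:id} contains the identification results and Section~\ref{sec:est} the estimators. Section~\ref{sec:conc} discusses limitations. The Appendix collects the proofs.

\section{Setup}\label{sec:setup}
A researcher observes one undirected network on $n$ individuals, and their behavior at waves $t=0,\dots,T$. We fix $T\ge1$ and let $n\to\infty$. Behavior takes finitely many values, and the \emph{history} $x_i=(x_i^0,\dots,x_i^T)$ of individual $i$ belongs to a known set $\cH$ of feasible histories. For instance, $\cH$ may contain all binary sequences, or only the nondecreasing ones if adoption is irreversible. We write $h|_t:=(h^0,\dots,h^t)$. The entry $x_i^0$ is called the \emph{baseline}, and may include discrete covariates.

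\subsection{Contagion model}
Individual $i$ has an unobserved type $u_i$ in a probability space $(U,\mu)$. Her baseline is a function of her type. We let $U_b$ be the set of types with baseline $b$, and take $\mu(U_b)>0$ for every feasible baseline.

She also has an unobserved response function $X_i$. For every finite multiset $\ba$ of feasible histories, $X_i(\ba)\in\cH$ is the history she would follow if her peers were seen to behave as in $\ba$. Its entry at wave $0$ is her baseline, and its entry at wave $t\ge1$ depends only on the truncation of $\ba$ at wave $t-1$. Observed histories are determined wave by wave from
\begin{equation}\label{eq:model}
x_i=X_i\big(\{x_j: j\text{ is linked to }i\}\big).
\end{equation}
This covers noisy threshold models, epidemics with spontaneous infection, and dynamic discrete choice with serially correlated shocks.

\begin{assumption}\label{ass:links}
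The pairs $(u_i,X_i)$ are i.i.d. Given these pairs, links are independent, and $i$ and $j$ are linked with probability $W(u_i,u_j)/n$. The kernel $W$ is symmetric and measurable, and $0\le W\le\wb$ for a known $\wb\ge1$.
\end{assumption}

The type space, the kernel and the law of $(u_i,X_i)$ are unknown and do not vary with $n$. Together they form a \emph{structure}. The limiting expected degree of type $u$ is $r(u):=\int W(u,u')\,d\mu(u')\le\wb$. Links may depend on baselines in any way. Baselines, however, have not yet been influenced through the network, as is the case when either the behavior or the network is new.

For a history $h$ through wave $t$, let $p(h\mid u,\ba):=\Pr[X_i(\ba)|_t=h\mid u_i=u]$.

\begin{assumption}\label{ass:pos}
There is $\eta>0$ such that $p(c|_{T-1}\mid u,\{a,a\})\ge\eta$ for all $a,c\in\cH$ and all $u\in U_{c^0}$.
\end{assumption}

This is a version of the usual positivity condition, which one would impose even if types were observed. It concerns only individuals with two peers, and it restricts neither the baseline nor the final wave. It holds when behavior is subject to shocks that are unrelated to links and can lead to any feasible action.

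\subsection{Causal quantities}
Consider a finite tree whose vertices are declared \emph{closed} or \emph{open}. A \emph{placement} of the tree is an injective map $v\mapsto i_v$ into the individuals that sends edges to links, and under which closed vertices have no further links.

A \emph{query} is such a tree together with a baseline $b_v$ for every vertex. In addition, each closed vertex $v$ carries a history $c_v\in\cH$ with $c_v^0=b_v$, and a \emph{display} $a_{vw}\in\cH$ for each neighbor $w$. The display is what $v$ is shown about $w$. Let $\ba_v$ be the multiset of displays at $v$. The \emph{frequency} of the query is $1/n$ times the number of placements with the stated baselines and with $X_{i_v}(\ba_v)=c_v$ at every closed vertex. We show below that it converges to
\begin{equation}\label{eq:psi}
\Psi:=\int\prod_v\varphi_v(u_v)\prod_{\text{edges }vw}W(u_v,u_w)\prod_v d\mu(u_v),
\end{equation}
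where $\varphi_v(u):=e^{-r(u)}p(c_v\mid u,\ba_v)$ for closed $v$, and $\varphi_v(u):=1\{u\in U_{b_v}\}$ for open $v$. A query \emph{preserves baselines} if $a_{vw}^0=b_w$ for all its displays.

To illustrate, take a star with a closed center and $d$ open leaves, and divide $\Psi$ by its sum over the center's possible histories. The result is the probability that an individual would follow a given history if her $d$ peers behaved as displayed, conditional on her degree and on the baselines. Changing one display at one wave gives the direct contagion effect discussed by \citet{st11}. Larger trees give joint counterfactuals for connected individuals.

\section{Asymptotic bias}\label{sec:bias}
We first describe what the data reveal. A \emph{pattern} is a finite tree with closed and open vertices, in which each vertex $v$ is labeled by a feasible history $h_v$ through some wave $t_v$, with $|t_v-t_w|\le1$ on every edge. Its frequency $N_n$ is $1/n$ times the number of placements with $x_{i_v}|_{t_v}=h_v$ for all $v$. Unlike the frequency of a query, it is observed.

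Consider the branching tree in which the children of a type-$u$ vertex form a Poisson process with intensity $W(u,\cdot)\mu$. Attach response functions independently given types and run \eqref{eq:model}, showing the root the multiset $\ba$ in addition to its children. Let $q(h\mid u,\ba)$ be the probability that a root of type $u$ follows $h$. If $h$ ends at wave $t$, both $p$ and $q$ involve $\ba$ only through wave $t-1$. Since the root is childless with probability $e^{-r(u)}$,
\begin{equation}\label{eq:qp}
q(h\mid u,\ba)\ge e^{-\wb}\,p(h\mid u,\ba).
\end{equation}

\begin{lemma}\label{lem:freq}
Suppose that Assumption~\ref{ass:links} holds. Consider a pattern with $M$ vertices and degrees at most $\Delta$, where $\Delta\ge2$. Let $\mathbf h_v$ be the multiset of labels adjacent to $v$. Let $\Lambda$ be the integral in \eqref{eq:psi} with $\varphi_v(u)$ replaced by $e^{-r(u)}p(h_v\mid u,\mathbf h_v)$ for closed $v$ and by $q(h_v\mid u,\mathbf h_v)$ for open $v$. Then, for $n\ge\max(2M,\wb)$,
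\[
\E(N_n-\Lambda)^2\le C\,(16\Delta\wb^2)^M/n,
\]
where $C$ depends only on $T$ and $\wb$. The same bound holds for the frequency of a query and its limit $\Psi$.
\end{lemma}

To see the resulting bias, let $T=2$, let behavior be binary, and let all baselines be zero. Among individuals with one peer, types have a law $\nu$ proportional to $re^{-r}\mu$. Let $y_a(u)$ be the probability that such an individual of type $u$ takes action $1$ at wave $2$ when shown action $a$ at wave $1$. The causal quantity is $\E_\nu[y_a]$. Her actual peer takes action $a$ with limiting probability
\[
\lambda_a(u):=\frac1{r(u)}\int W(u,u')\,q\big((0,a)\mid u',\{0\}\big)\,d\mu(u').
\]

\begin{proposition}\label{prop:bias}
Suppose that Assumption~\ref{ass:links} holds and that $\int r\lambda_a\,d\mu>0$. Among individuals whose only peer took action $a$ at wave $1$, the share taking action $1$ at wave $2$ converges in probability to
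\[
\E_\nu[y_a]+\frac{\mathrm{Cov}_\nu(y_a,\lambda_a)}{\E_\nu[\lambda_a]}.
\]
\end{proposition}

This is the confounding described by \citet{st11}. Selecting on the peer's behavior changes the distribution of the individual's own type. The two shares can differ when $y_0=y_1$, and since $\lambda_a$ depends on the type, it cannot be used as a propensity score.

\section{Identification}\label{sec:id}
We call a quantity \emph{identified} if it is the same in any two structures that satisfy the maintained assumptions and give the same limit $\Lambda$ for every pattern. Section~\ref{sec:est} turns identification into estimation from a single network.

\subsection{Later waves}
We associate with each query a family of patterns, obtained by \emph{stretching} its edges. Choose an integer $m_{vwt}\ge1$ for each closed vertex $v$, neighbor $w$ and wave $t\le T-1$. Let $J$ be the number of these integers, $\bm$ their vector and $|\bm|$ their sum. We take $J\ge1$, since otherwise the query is already a pattern.

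For each closed $v$ and neighbor $w$, grow a path of new open vertices from $v$. It consists of $T$ segments, in the order $t=T-1,\dots,0$. Segment $t$ has $2m_{vwt}$ vertices, labeled alternately
\[
a_{vw}|_t,\quad c_v|_t,\quad a_{vw}|_t,\quad c_v|_t,\quad\dots,\quad a_{vw}|_t,\quad c_v|_t .
\]
Call the last vertex of the path $v_w$, and put $v_w:=v$ if $v$ is open. Replace every original edge $vw$ by the edge $v_ww_v$. Finally, label the original closed vertices by $c_v$ and the original open ones by $b_v$. Figure~\ref{fig:path} gives an example.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[nd/.style={circle,draw,thick,minimum size=4mm,inner sep=0pt}]
\node[nd,fill=black,label=below:{$c_v$},label=above:{$v$}] (0) at (0,0) {};
\node[nd,label=below:{$a_{vw}|_1$}] (1) at (2,0) {};
\node[nd,label=below:{$c_v|_1$}] (2) at (4,0) {};
\node[nd,label=below:{$a_{vw}|_0$}] (3) at (6,0) {};
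\node[nd,label=below:{$c_v|_0$},label=above:{$v_w$}] (4) at (8,0) {};
\node[nd,label=below:{$b_w$},label=above:{$w$}] (5) at (10,0) {};
\draw[thick] (0)--(1)--(2)--(3)--(4)--(5);
\end{tikzpicture}
\caption{A stretched edge from a closed vertex $v$ to an open vertex $w$, for $T=2$}
\label{fig:path}
\end{figure}

In the stretched pattern, $v$ really does see $\ba_v$. The labels lose one wave per segment, so the far end of each path specifies nothing beyond a baseline. Define
\[
\Theta(\bm):=\wb^{-2|\bm|}\,\Lambda(\text{pattern stretched by }\bm).
\]
These are our network-lagged moments. The next lemma shows that the causal quantity is the missing moment at lag zero.

Let $Q_{bb'}:L^2(U_{b'})\to L^2(U_b)$ be the integral operator with kernel $W/\wb$. Symmetry of $W$ gives $Q_{b'b}=Q_{bb'}^*$. For closed $v$, write $a=a_{vw}$ and $c=c_v$, and let $\alpha_t$ and $\gamma_t$ denote multiplication by $q(a|_t\mid\cdot,\{c,c\})$ and $q(c|_t\mid\cdot,\{a,a\})$. Put
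\[
B_{vwt}:=Q_{c^0a^0}\,\alpha_t\,Q_{c^0a^0}^*\,\gamma_t,\qquad
\Phi_{vw}:=B_{vw,T-1}^{\,m_{vw,T-1}}\cdots B_{vw0}^{\,m_{vw0}},
\]
and put $\Phi_{vw}:=I$ for open $v$.

\begin{lemma}\label{lem:stretch}
The number $\Theta(\bm)$ is the integral in \eqref{eq:psi} with $W$ replaced, on each edge $vw$, by the kernel of $\wb\,\Phi_{vw}Q_{b_vb_w}\Phi_{wv}^*$. This formula extends $\Theta$ to all vectors of nonnegative integers, and $\Theta(\mathbf 0)=\Psi$.
\end{lemma}

To extrapolate, define the polynomial $\pi_k$ of degree $k$ and the coefficients $f_{km}$ by
\begin{equation}\label{eq:filter}
\pi_k(\sin^2\theta)=\frac{\sin((2k+1)\theta)}{(2k+1)\sin\theta},\qquad
F_k(s):=1-\pi_k(s)=\sum_{m=1}^kf_{km}s^m .
\end{equation}
Since $\pi_k(0)=1$, the polynomial $F_k$ has no constant term. Hence
\begin{equation}\label{eq:psik}
\Psi_k:=\sum_{\bm\in\{1,\dots,k\}^J}\Big(\prod_{j=1}^Jf_{km_j}\Big)\Theta(\bm)
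\end{equation}
involves observable patterns only, with weights that do not depend on the structure.

\begin{theorem}\label{thm:main}
Suppose that Assumptions~\ref{ass:links} and \ref{ass:pos} hold. For every query that preserves baselines and every $k\ge1$,
\[
|\Psi_k-\Psi|\le C/k,
\]
where $C$ depends only on the query, $T$, $\wb$ and $\eta$. In particular, $\Psi$ is identified.
\end{theorem}

The theorem does not assume that $Q_{bb'}$ is injective, or that types can be told apart. The alternating labels make $B_{vwt}$ similar to a positive semidefinite operator. Extrapolation loses only its null space, and by positivity the link operator has no component there. Whatever homophily can transmit across a link, the network lags can recover.

The theorem also delivers network-wide counterfactuals. An \emph{exposure policy} is a map $g:\cH\times\cH\to\cH$, where $g(c,c')$ is what an individual with history $c$ is shown about a peer with history $c'$. We require that $g(c,c')^0=(c')^0$, and that $g(c,c')|_t$ depend only on $c|_t$ and $c'|_t$. Under the policy, histories are determined wave by wave from
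\[
x_i^g=X_i\big(\{g(x_i^g,x_j^g): j\text{ is linked to }i\}\big).
\]
A \emph{local statistic} is an average $n^{-1}\sum_i\phi_i$, where $\phi_i$ is a fixed bounded function of the rooted network and the histories within a fixed distance of $i$, not depending on individuals' names.

\begin{corollary}\label{cor:policy}
Suppose that Assumptions~\ref{ass:links} and \ref{ass:pos} hold. Under every exposure policy, every local statistic has a probability limit, and this limit is identified.
\end{corollary}

One policy alters what is seen at a single wave and lets the consequences cascade. Another, available when constant histories are feasible, shows every peer as remaining at her baseline. Comparing the similarity of friends under that policy with their observed similarity measures how much of it is due to contagion after the baseline.

\subsection{The initial wave}
Baselines are different because links may depend on them directly. This case matters when the researcher has only two waves. Consider the range condition
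\begin{equation}\label{eq:range}
\text{for each }b,\text{ the closure of the range of }Q_{bb'}\text{ does not depend on }b'.
\end{equation}
Equivalently, the null space of $Q_{b'b}$ does not depend on $b'$. A contrast between types that shows in their links to one baseline group must show in their links to every group.

\begin{theorem}\label{thm:initial}
Suppose that Assumptions~\ref{ass:links} and \ref{ass:pos} and condition \eqref{eq:range} hold. Then $\Psi$ is identified for every query.
\end{theorem}

\begin{proposition}\label{prop:generic}
Condition \eqref{eq:range} holds in each of the following cases.
\begin{enumerate}
\item Types are pairs $u=(\xi,b)$ with $\Pr[b\mid\xi]>0$ for all $b$ and $\xi$, and $W(u,u')=W_0(\xi,\xi')\kappa(b,b')$ with $\kappa>0$.
\item The type space is $[0,1]$ with Lebesgue measure, the sets $U_b$ are given, and $W$ belongs to a certain dense $G_\delta$ subset of the symmetric kernels with values in $[0,\wb]$, under the $L^2$ distance.
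\end{enumerate}
\end{proposition}

The first case combines arbitrary latent homophily with multiplicative homophily on behavior. The second says that, in the topological sense, homophily and contagion are generically not confounded even with two waves. The exceptions are real, however.

\begin{proposition}\label{prop:counter}
For $T=1$ there are two structures that satisfy Assumptions~\ref{ass:links} and \ref{ass:pos}, with three types and $W>0$, and that agree on every $\Lambda$ but disagree on $\Psi$ for some query. No estimator of this $\Psi$ is consistent under both.
\end{proposition}

Inserting a constant initial wave into this example shows that Assumption~\ref{ass:pos} cannot be dropped from Theorem~\ref{thm:main}.

\section{Estimation}\label{sec:est}
Let $\widehat\Theta(\bm)$ be $\wb^{-2|\bm|}$ times the observed frequency of the stretched pattern. Both estimators below are functions of these counts. Neither estimates a type, the kernel or a response function.

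\subsection{Arbitrary kernels}
Let $\Delta\ge2$ bound the degrees in the query. Define $\widehat\Psi$ by \eqref{eq:psik}, with $\widehat\Theta$ in place of $\Theta$ and with $k$ equal to
\[
k_n:=\max\Big\{1,\Big\lfloor\frac{\log n}{4J\log(144\Delta\wb^2)}\Big\rfloor\Big\}.
\]

\begin{proposition}\label{prop:uniform}
Suppose that Assumptions~\ref{ass:links} and \ref{ass:pos} hold.
\begin{enumerate}
\item If the query preserves baselines, then $\E(\widehat\Psi-\Psi)^2\le C/(\log n)^2$ for $n\ge n_0$, where $C$ and $n_0$ depend only on the query, $T$, $\wb$ and $\eta$.
\item Each limit in Corollary~\ref{cor:policy} has an estimator that is consistent uniformly over all structures with given $\wb$ and $\eta$.
\item If \eqref{eq:range} holds and the query alters baselines across one edge only, then $\widehat\Psi$ is consistent.
\end{enumerate}
\end{proposition}

The first two statements require no smoothness, no bound on the dimension of types, and no lower bound on the strength of the instruments.

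\subsection{Finite-rank kernels}
Suppose now that the integral operator of $W$ has rank at most a known integer $R$. This covers stochastic block models, their degree-corrected and mixed-membership versions, and random dot product graphs. Extrapolation can then be made exact, as in Prony's method.

For each $j\le J$, with $\mathbf e_j$ the $j$th unit vector, consider the linear system
\begin{equation}\label{eq:prony}
\Theta(\bm)=\sum_{l=1}^R\beta_{jl}\,\Theta(\bm+l\mathbf e_j),\qquad\bm\in\{1,\dots,R\}^J.
\end{equation}
Replace $\Theta$ by $\widehat\Theta$, set the singular values of the coefficient matrix that fall below $n^{-1/4}$ to zero, and let $(\widehat\beta_{jl})_l$ be the least squares solution of minimal norm. Define
\[
\widetilde\Psi:=\sum_{\bm\in\{1,\dots,R\}^J}\Big(\prod_{j=1}^J\widehat\beta_{jm_j}\Big)\widehat\Theta(\bm).
\]

\begin{proposition}\label{prop:rootn}
Suppose that Assumptions~\ref{ass:links} and \ref{ass:pos} hold and that $W$ has rank at most $R$. For every query that preserves baselines, $\widetilde\Psi-\Psi=O_p(n^{-1/2})$.
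\end{proposition}

The rate is pointwise in the structure. It holds even in block models whose communities cannot be recovered from the links better than by chance \citep{mns15}.

\section{Concluding remarks}\label{sec:conc}
In a sparse network with conditionally independent links, latent homophily does not prevent nonparametric identification of contagion. The kernel that confounds a link also generates the paths that correct it.

The result has limits. Behavior is discrete, the network is fixed over time, and the process is observed from its start. Assumption~\ref{ass:links} excludes shocks shared by friends, and it produces few triangles. Our interventions change what peers see, so they do not separate an individual's own state dependence from her heterogeneity. Finally, the estimators rely on long and possibly rare patterns. We have not studied them in finite samples, and we do not claim that the rate $1/\log n$ is optimal. Unobserved early waves and clustered networks are the natural next problems.

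\clearpage
\appendix
\begin{center}{\Large Appendix}\end{center}
\section{Proofs for results in the main text}

\subsection{Proof of Lemma~\ref{lem:freq}}
\paragraph{Branching approximation.}
Fix $M$ individuals, called roots, and a forest $H$ on them. Condition on their types and on the presence of the links of $H$, and then remove these links. For $L\ge1$, the \emph{explored graph} consists of the roots and all remaining links with an endpoint at distance less than $L$ from the roots, together with the types. We claim that its law is within total variation distance
\begin{equation}\label{eq:tv}
C_{L,\wb}\,M^2/n
\end{equation}
of the law of $M$ independent branching trees of depth $L$ with the same root types.

In both models, order the children of each vertex uniformly at random. Consider an ordered forest of depth at most $L$ on these roots, with $K$ vertices in total. Let $D$ be its set of vertices of depth less than $L$, let $d_v$ be the number of children of $v$, and let $\rho:=\sum_{v\in D}r(u_v)\le K\wb$. In the branching model, the density of this forest with respect to $\mu^{K-M}$ is
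\[
e^{-\rho}\prod_{\text{edges}}W\Big/\prod_{v\in D}d_v!\,.
\]
In the network, $e^{-\rho}$ is replaced by a product of three factors. Suppose that $3\wb^2K^2<n$.
\begin{itemize}
\item The choice of the other individuals gives $(n-M)\cdots(n-K+1)/n^{K-M}\ge1-K^2/n$.
\item The links that must be absent among the $K$ vertices give at least $1-\wb K^2/n$.
\item The absence of links from $D$ to everyone else gives
\[
\Big(\int\prod_{v\in D}\Big(1-\frac{W(u_v,u)}n\Big)d\mu(u)\Big)^{n-K}\ge\Big(1-\frac\rho n\Big)^n\ge e^{-\rho}\Big(1-\frac{\rho^2}n\Big).
\]
\end{itemize}
The ratio of the densities is therefore at least $1-3\wb^2K^2/n$, a bound that is trivial when $3\wb^2K^2\ge n$. The total variation distance is thus at most $3\wb^2\E[K^2]/n$, with the expectation taken in the branching model. Each tree is dominated by a Galton--Watson tree with Poisson$(\wb)$ offspring, so $\E[K^2]\le C_{L,\wb}M^2$. This proves \eqref{eq:tv}. Attaching response functions independently given types does not increase the distance.

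\paragraph{Factorization.}
Let $H$ be the tree of the pattern and take $L=T$. Whether the roots match the pattern is determined by $H$, the explored graph and the response functions, because an individual at distance $s$ matters only through wave $T-s$. In the branching model, closed vertices must be childless, which gives the factors $e^{-r(u_v)}$.

For each $v$, run an auxiliary process through wave $t_v$ on $v$ and its branching tree alone, showing $v$ the labels $\mathbf h_v$ in place of its neighbors in $H$. Let $A_t$ be the event that every $v$ follows its label through wave $\min(t,t_v)$ in the actual process, and let $A_t'$ be the same event for the auxiliary processes. Clearly $A_0=A_0'$.

Suppose that $A_{t-1}=A_{t-1}'$, and consider a vertex with $t_v\ge t$. Its neighbors have $t_w\ge t-1$, so on $A_{t-1}$ they follow their labels through wave $t-1$. Then $v$ and its branching tree receive the same inputs through wave $t-1$ in both processes, and behave identically through wave $t$. Hence $A_t=A_t'$.

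The auxiliary processes are independent given the root types. The probability of a match in the branching model is therefore the product of the vertex factors in the lemma. For a query, the corresponding product $\prod_v\varphi_v(u_v)$ is immediate.

\paragraph{Moments.}
The links of $H$ are present with probability $n^{-(M-1)}\prod W$. Summing over the $n(n-1)\cdots(n-M+1)$ choices of roots, and using \eqref{eq:tv} and $\Lambda\le\wb^M$, gives
\[
|\E N_n-\Lambda|\le CM^2\wb^M/n .
\]
The same argument applied to two disjoint copies of $H$ shows that disjoint pairs of placements contribute $\Lambda^2$ to $\E N_n^2$, up to an error of $CM^2\wb^{2M}/n$.

An overlapping pair of placements determines an injection $\sigma$ from a nonempty set $S$ of vertices of $H$ into $H$. The edges within $S$ that $\sigma$ maps to edges form a forest on $S$, with $\ell\ge1$ components, say. The union of the two placements has $2M-|S|$ vertices and $2(M-1)-(|S|-\ell)$ edges. So each $\sigma$ contributes at most $\wb^{2M}n^{-\ell}$ to $\E N_n^2$.

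There are at most $(4\Delta)^MM^\ell$ injections with $\ell$ components. Indeed, there are at most $2^M$ choices of $S$, $2^M$ choices of the forest, $M$ images for one vertex in each component, and $\Delta$ images for each further vertex. Since $n\ge2M$, overlapping pairs contribute at most $2M(4\Delta\wb^2)^M/n$ in total. The lemma follows from $M^2\le4^M$ and
\[
\E(N_n-\Lambda)^2=(\E N_n^2-\Lambda^2)-2\Lambda(\E N_n-\Lambda).
\]

\subsection{Proof of Proposition~\ref{prop:bias}}
Apply Lemma~\ref{lem:freq} to one edge, with a closed vertex labeled $(0,c^1,c^2)$ and an open vertex labeled $(0,a)$. Summing over $c^1$ with $c^2=1$ gives the limit $\int e^{-r}r\lambda_ay_a\,d\mu$. Summing over $c^1$ and $c^2$ gives $\int e^{-r}r\lambda_a\,d\mu$. The ratio is $\E_\nu[\lambda_ay_a]/\E_\nu[\lambda_a]$, which is the stated expression.

\subsection{Proof of Lemma~\ref{lem:stretch}}
A closed vertex is labeled through wave $T$ and its new neighbors through wave $T-1$. Consecutive segments differ by one wave, and each edge $v_ww_v$ joins two vertices labeled through wave $0$. The stretched tree is thus a pattern. Its original vertices have the factors $\varphi_v$.

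Consider segment $t\ge1$ of the path from $v$ toward $w$. A vertex labeled $a|_t$ has two neighbors whose labels agree with $c$ through wave $t-1$, so its factor is $\alpha_t$. A vertex labeled $c|_t$ has two neighbors whose labels agree with $a$ through wave $t-1$, so its factor is $\gamma_t$. This includes the last vertex of the segment, whose outer neighbor is labeled $a|_{t-1}$. In segment $0$ the factors are the indicators $\alpha_0$ and $\gamma_0$ of the baselines, whatever the neighbors.

Each pair of new vertices adds two edges, so integrating out its types applies $\wb^2B_{vwt}$. The edge $v_ww_v$ applies $\wb Q_{b_vb_w}$. The path grown from $w$ is traversed backward, which gives the adjoint. Dividing by $\wb^{2|\bm|}$ proves the formula. At $\bm=\mathbf 0$ every $\Phi_{vw}$ is the identity, and the formula reduces to \eqref{eq:psi}.

\subsection{Proof of Theorem~\ref{thm:main}}
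Unmarked norms are $L^2$ operator norms. By \eqref{eq:filter}, for $s\in[0,1]$,
\begin{equation}\label{eq:cheb}
|\pi_k(s)|\le1,\qquad \sqrt s\,|\pi_k(s)|\le\frac1{2k+1}.
\end{equation}

\paragraph{One segment.}
Fix $(v,w,t)$ and write $Q=Q_{c^0a^0}$ and $B=Q\alpha Q^*\gamma$. Let $\varepsilon:=\eta e^{-\wb}$. By Assumption~\ref{ass:pos} and \eqref{eq:qp}, we have $\varepsilon\le\alpha\le1$ on $U_{a^0}$ and $\varepsilon\le\gamma\le1$ on $U_{c^0}$. Put $G:=\gamma^{1/2}Q\alpha^{1/2}$, so that $\|G\|\le1$ and
\[
B=\gamma^{-1/2}GG^*\gamma^{1/2},\qquad Q=\gamma^{-1/2}G\alpha^{-1/2}.
\]
For every polynomial $P$, we obtain $P(B)=\gamma^{-1/2}P(GG^*)\gamma^{1/2}$ and
\begin{equation}\label{eq:push}
P(B)Q=\gamma^{-1/2}P(GG^*)G\alpha^{-1/2}=Q\,\alpha^{1/2}P(G^*G)\alpha^{-1/2}.
\end{equation}
The spectra of $GG^*$ and $G^*G$ lie in $[0,1]$, and $\|\pi_k(GG^*)G\|^2=\|\pi_k(GG^*)^2GG^*\|$. The spectral theorem and \eqref{eq:cheb} now give
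\[
\|F_k(B)\|\le\frac2{\sqrt\varepsilon},\qquad
F_k(B)Q=QV\ \text{ with }\|V\|\le\frac2{\sqrt\varepsilon},\qquad
\|F_k(B)Q-Q\|\le\frac1{\varepsilon(2k+1)}.
\]

\paragraph{One path.}
Let $\Gamma_{vw}:=F_k(B_{vw,T-1})\cdots F_k(B_{vw0})$ for closed $v$, and $\Gamma_{vw}:=I$ for open $v$. All segments of a path share the same $Q$, and
\[
\Gamma_{vw}Q-Q=\sum_{t=0}^{T-1}F_k(B_{vw,T-1})\cdots F_k(B_{vw,t+1})\big(F_k(B_{vwt})Q-Q\big).
\]
With $\chi:=(2/\sqrt\varepsilon)^T$, it follows that
\begin{equation}\label{eq:path}
\|\Gamma_{vw}\|\le\chi,\qquad
\Gamma_{vw}Q=QV_{vw}\ \text{ with }\|V_{vw}\|\le\chi,\qquad
\|\Gamma_{vw}Q-Q\|\le\frac{T\chi}{\varepsilon k}.
\end{equation}
So far we have not used that baselines are preserved.

\paragraph{One edge.}
By Lemma~\ref{lem:stretch} and multilinearity, $\Psi_k$ is the integral in \eqref{eq:psi} with the operator $\wb Q_{b_vb_w}$ on each edge replaced by $\wb E_{vw}$, where
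\[
E_{vw}:=\Gamma_{vw}Q_{b_vb_w}\Gamma_{wv}^*=E_{wv}^* .
\]
Because baselines are preserved, the operator $Q$ in \eqref{eq:path} is $Q_{b_vb_w}$ for the path from $v$, and its adjoint for the path from $w$. Writing $Q=Q_{b_vb_w}$, we have
\[
E_{vw}-Q=\Gamma_{vw}\big(\Gamma_{wv}Q^*-Q^*\big)^*+\big(\Gamma_{vw}Q-Q\big),
\]
so $\|E_{vw}-Q\|\le2T\chi^2/(\varepsilon k)$. Moreover, $E_{vw}=QV_{vw}\Gamma_{wv}^*$, and $\|Qf\|_\infty\le\|f\|_2$ because the kernel of $Q$ is bounded by one. Hence, in both orientations of every edge,
\begin{equation}\label{eq:sup}
\|E_{vw}f\|_\infty\le\chi^2\|f\|_2 .
\end{equation}

\paragraph{The tree.}
Let the query have $e$ edges. Replace $E_{vw}$ by $Q_{b_vb_w}$ one edge at a time. Each replacement changes the integral by
\[
\wb^{\,e}\,\big\langle\psi_v,(E_{vw}-Q_{b_vb_w})\psi_w\big\rangle
\]
up to sign, where $\psi_v$ and $\psi_w$ are obtained by integrating out the two sides of the edge. These functions are built from the leaves inward, by multiplying by factors $0\le\varphi\le1$ and applying operators that satisfy \eqref{eq:sup}. Thus $\|\psi_v\|_\infty\|\psi_w\|_\infty\le\chi^{2(e-1)}$. Summing over the edges,
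\[
|\Psi_k-\Psi|\le\frac{2eT(\wb\chi^2)^e}{\varepsilon k}.
\]

\subsection{Proof of Corollary~\ref{cor:policy}}
Let $\phi_i$ depend on individuals within distance $D$ of $i$, with $|\phi_i|\le1$, and put $L:=D+T$. Consider the graph explored to depth $L$ from the single root $i$. By \eqref{eq:tv} and Markov's inequality, it is a tree with at most $K$ vertices, except with probability $C/K+C/n$. The constant depends only on $L$ and $\wb$.

On such a tree, declare the vertices of depth $L$ open and the others closed. Assign to each open vertex $w$ a fixed feasible history $c_w$ that depends only on its baseline and starts with it, and run the policy at the closed vertices. A vertex of depth $L-s$ then has its correct counterfactual history through wave $s$. In particular, $\phi_i$ is unchanged.

By induction on the wave, the closed vertices follow histories $(c_v)$ in this truncated process if and only if
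\[
X_{i_v}\big(\{g(c_v,c_w):w\text{ adjacent to }v\}\big)=c_v\quad\text{for every closed }v.
\]
This is the event of a query with displays $a_{vw}=g(c_v,c_w)$, which preserves baselines. The share of individuals with a given labeled rooted tree is the frequency of that query, divided by the number of automorphisms of the labeled rooted tree.

The local statistic is therefore within $C/K+C/n$, in mean absolute value, of a known finite linear combination of query frequencies. By Lemma~\ref{lem:freq}, this combination converges in mean to a constant $\tau_K$, which is identified by Theorem~\ref{thm:main}. It follows that $|\tau_K-\tau_{K'}|\le C/K+C/K'$. Hence $\tau_K$ has a limit $\tau$, which is identified and is the probability limit of the statistic, and
\begin{equation}\label{eq:trunc}
|\tau_K-\tau|\le C/K .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:initial}}
By \eqref{eq:path}, the operators $\Gamma_{vw}$ are bounded uniformly in $k$, and converge strongly to the identity on the range of $Q_{b_va_{vw}^0}$. They therefore do so on its closure, which contains the range of $Q_{b_vb_w}$ by \eqref{eq:range}. Since $Q_{b_vb_w}$ is compact, $\|\Gamma_{vw}Q_{b_vb_w}-Q_{b_vb_w}\|\to0$. The decomposition used for one edge in the proof of Theorem~\ref{thm:main} then gives
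\begin{equation}\label{eq:edge}
\|E_{vw}-Q_{b_vb_w}\|\to0 .
\end{equation}

Now use a separate order $k$ for each edge in \eqref{eq:psik}. The result is still a known linear combination of pattern limits. For fixed $k$, each $E_{vw}$ has a bounded kernel. Holding the other orders fixed, \eqref{eq:edge} thus allows us to send the order of one edge to infinity, which replaces its operator by $Q_{b_vb_w}$. Doing so for each edge in turn expresses $\Psi$ as an iterated limit of identified quantities.

\subsection{Proof of Proposition~\ref{prop:generic}}
\paragraph{Multiplicative homophily.}
For $f\in L^2(U_b)$, the value of $Q_{b'b}f$ at $(\xi',b')$ is a positive multiple of $\int_{U_b}W_0(\xi',\xi)f(\xi,b)\,d\mu$. The law of $\xi'$ given $b'$ is equivalent to the marginal law of $\xi'$. Hence the null space of $Q_{b'b}$ does not depend on $b'$. Its orthogonal complement is the closure of the range of $Q_{bb'}$.

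\paragraph{Generic kernels.}
The space of kernels is complete. Fix $b$, $b'$, an integer $l\ge1$, and a function $f$ from a countable dense set of bounded functions in $L^2(U_b)$. The set $O$ of kernels for which $\|Q_{bb'}z-f\|_2<1/l$ for some $z$ is open. We show that it is dense.

It suffices to approximate a kernel $W$ with values in $[\epsilon,\wb-\epsilon]$ for some $\epsilon>0$. Let $z_N$ be the $N$th Rademacher function multiplied by the indicator of $U_{b'}$. Then $z_N\to0$ weakly and $\|z_N\|_2^2=\mu(U_{b'})$. For small $\delta>0$, the kernel
\[
W_N:=W+\delta\,(f\otimes z_N+z_N\otimes f)
\]
is admissible and lies within $2\delta\|f\|_\infty$ of $W$. Identifying kernels with their operators, compactness of $W$ gives
\[
W_Nz_N=Wz_N+\delta\mu(U_{b'})f+\delta\langle f,z_N\rangle z_N\longrightarrow\delta\mu(U_{b'})f\quad\text{in }L^2 .
\]
So $W_N\in O$ for large $N$. By Baire's theorem, the intersection of the countably many sets $O$ is a dense $G_\delta$. On it, every $Q_{bb'}$ has dense range.

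\subsection{Proof of Proposition~\ref{prop:counter}}
Let behavior be binary and let the types be $0$, $+$ and $-$. Type $0$ has baseline $0$ and mass $1/2$. The other two have baseline $1$, with $\mu(+)=e^{1/2}\mu(-)$. Let $W(+,0)=W(0,+)=2$, and $W=1$ otherwise. Then $r(+)=3/2$ and $r(-)=1$, so $\mu(+)e^{-r(+)}=\mu(-)e^{-r(-)}=:\omega$.

At wave $1$, everyone takes action $1$ with probability $1/2$, with one exception. In structure $s\in\{0,1\}$, an individual of type $\pm$ who is shown exactly one peer, with baseline $1$, does so with probability $1/2\pm s/4$. Assumption~\ref{ass:pos} is trivial because $T=1$.

Consider the query with a closed vertex with history $(1,1)$, and one open neighbor that has baseline $0$ but is displayed with baseline $1$. Its value depends on $s$:
\[
\Psi=\frac\omega2\Big[2\Big(\frac12+\frac s4\Big)+\Big(\frac12-\frac s4\Big)\Big].
\]

The network and the baselines have the same law in both structures. Given them, the signs of the individuals with baseline $1$ are independent, because links among these individuals do not depend on signs. Let $Z$ be the number of individuals with baseline $0$. For an individual with baseline $1$ whose only peer has baseline $1$, the conditional odds of type $+$ are
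\[
e^{1/2}\Big(\frac{1-2/n}{1-1/n}\Big)^{Z}=1+O(K/\sqrt n)\qquad\text{on the event }|Z-n/2|\le K\sqrt n,
\]
for each fixed $K\ge1$. On this event, the actions at wave $1$ are conditionally independent, with success probabilities $1/2$ when $s=0$ and $1/2+O(K/\sqrt n)$ when $s=1$. Under $s=0$, the conditional likelihood ratio thus has second moment at most $(1+CK^2/n)^n\le e^{CK^2}$ for large $n$.

By the Cauchy--Schwarz and Chebyshev inequalities, every observable event $A$ then satisfies
\[
\Pr\nolimits_1[A]\le\big(e^{CK^2}\Pr\nolimits_0[A]\big)^{1/2}+\frac1{4K^2}.
\]
As $K$ is arbitrary, a statistic that converges in probability to a constant when $s=0$ converges to the same constant when $s=1$. Both claims follow.

\subsection{Proof of Proposition~\ref{prop:uniform}}
Up to sign, $(2k+1)z\,\pi_k(z^2)$ is the Chebyshev polynomial of degree $2k+1$. The three-term recurrence of these polynomials gives $\sum_m|f_{km}|\le3^{2k+1}$. If the query has $M_0$ vertices, the patterns in \eqref{eq:psik} have at most $M_0+2Jk$ vertices, and degrees at most $\Delta$. Lemma~\ref{lem:freq} and Minkowski's inequality give, for large $n$ and any query,
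\[
\big(\E(\widehat\Psi-\Psi_{k_n})^2\big)^{1/2}\le C\,(144\Delta\wb^2)^{Jk_n}n^{-1/2}\le Cn^{-1/4}.
\]

Part 1 follows from Theorem~\ref{thm:main}. For Part 2, each $\tau_K$ is a known finite combination of query limits, so Part 1 estimates it with a mean absolute error that vanishes uniformly. In view of \eqref{eq:trunc}, it suffices to let $K$ grow slowly enough with $n$.

For Part 3, repeat the edge replacements in the proof of Theorem~\ref{thm:main}, starting with the edge across which baselines are altered. All other edges satisfy \eqref{eq:sup}, so by \eqref{eq:edge} the first replacement changes the integral by $o(1)$. The remaining ones change it by $O(1/k)$. Hence $\Psi_{k_n}\to\Psi$.

\subsection{Proof of Proposition~\ref{prop:rootn}}
\paragraph{Existence of a solution.}
Fix $j=(v,w,t)$, with $Q$, $B$ and $G$ as in the proof of Theorem~\ref{thm:main}. The operator $GG^*$ has at most $R$ nonzero eigenvalues $\lambda$. Let $P(s):=\prod_\lambda(1-s/\lambda)=1-\sum_{l=1}^R\beta_{jl}^*s^l$. Then $P(GG^*)G=0$, so $P(B)Q=0$ by \eqref{eq:push}. The operators of the other segments of the same path map into the range of $Q$, and $Q=Q_{b_vb_w}$. Lemma~\ref{lem:stretch} therefore gives
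\begin{equation}\label{eq:rec}
\Theta(\bm)=\sum_{l=1}^R\beta_{jl}^*\,\Theta(\bm+l\mathbf e_j)\qquad\text{for all }\bm\ge\mathbf 0 .
\end{equation}
In particular, \eqref{eq:prony} has a solution.

\paragraph{Every solution extrapolates correctly.}
Let $(\beta_{jl})_l$ solve \eqref{eq:prony}, and put $D(\bm):=\Theta(\bm)-\sum_l\beta_{jl}\Theta(\bm+l\mathbf e_j)$. The array $D$ vanishes on $\{1,\dots,R\}^J$. As a combination of shifts of $\Theta$, it satisfies \eqref{eq:rec} in every coordinate. By induction on the number of zero coordinates, it vanishes on $\{0,\dots,R\}^J$. Starting from $\bm=\mathbf 0$ and using this for $j=1,\dots,J$ in turn,
\[
\Psi=\Theta(\mathbf 0)=\sum_{\bm\in\{1,\dots,R\}^J}\Big(\prod_{j=1}^J\beta_{jm_j}\Big)\Theta(\bm).
\]

\paragraph{Sampling error.}
Only finitely many patterns are used, so Lemma~\ref{lem:freq} gives $\widehat\Theta-\Theta=O_p(n^{-1/2})$ for all of them. By Weyl's inequality for singular values, each truncated coefficient matrix is within $O_p(n^{-1/2})$ of the true one, and has the same rank with probability tending to one. The Moore--Penrose inverse is smooth on matrices of fixed rank. Hence $(\widehat\beta_{jl})_l$ is within $O_p(n^{-1/2})$ of the solution of \eqref{eq:prony} with minimal norm. Substituting into the last display proves the result.

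\end{document}
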